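\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Div}{div}
\newcommand{\hvol}{\widehat{\vol}}
\newcommand{\m}{\mathfrak m}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
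\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\piet}{\pi_1^{\mathrm{\acute et}}}
\newcommand{\pistr}{\pi_1^{\mathrm{str}}}

\begin{document}
\title[Stratified fundamental groups of KLT singularities]{On the local stratified fundamental group of KLT singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a KLT singularity of any dimension $d$ over an algebraically closed field of any characteristic $p>0$. We prove that every stratified bundle on the regular locus of its completion has finite monodromy. More precisely, the local stratified fundamental group scheme equals the local \'etale fundamental group, and its order is at most $d^d$ divided by the local volume. Resolution of singularities is not used.
\end{abstract}
\maketitle

\section{Introduction}

We work in the following situation.

\begin{setup}\label{setup}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $(X,\Delta)$ be a KLT pair of dimension $d\ge2$ over $k$. That is, $X$ is a normal variety, $\Delta$ is an effective $\mathbb Q$-divisor, $K_X+\Delta$ is $\mathbb Q$-Cartier, and every prime divisor over $X$ has positive log discrepancy. Let $x\in X$ be a closed point and $S=\Spec\sO^{\mathrm{sh}}_{X,x}$. Let $S^\circ\subset S$ be a regular open subset that is big, meaning that its complement has codimension at least $2$. Let $(R,\m)$ be the completion of $\sO_{X,x}$, and let $U\subset\Spec R$ be the preimage of $S^\circ$.
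\end{setup}

Over $\mathbb C$, Xu proved that the local \'etale fundamental group of a KLT singularity is finite \cite{Xu}. Braun strengthened this to the topological fundamental group of the regular locus \cite{Braun}, and Xu--Zhuang bounded its order by $d^d/\hvol$ \cite{XZ}. Here $\hvol$ is Li's local volume \cite{Li}. In positive characteristic, Carvajal-Rojas, Schwede and Tucker treated strongly $F$-regular singularities \cite{CRST}. For KLT threefolds with $p>5$, Xu--Zhang proved that a tame quotient is finite \cite{XuZhang}. Our starting point is the theorem of Carvajal-Rojas and St\"abler \cite[Theorem A]{CRS}: if $d=3$ and $p>5$, then $\piet(S^\circ)$ is finite of order prime to $p$.

These results in positive characteristic concern finite covers, as Xu's does. Local systems with possibly infinite monodromy are represented in characteristic $p$ by \emph{stratified bundles} \cite{Gieseker}. These are sequences of vector bundles $(E_n)_{n\ge0}$ with isomorphisms $F^*E_{n+1}\cong E_n$. Their Tannaka group $\pistr$ is a pro-algebraic group whose largest profinite quotient is $\piet$. Esnault--Mehta showed that $\piet=1$ implies $\pistr=1$ for smooth projective varieties \cite{EM}, and Esnault--Srinivas did so for regular loci of normal projective varieties over $\overline{\mathbb F}_p$ \cite{ES}. See \cite{Vial} for fundamental group schemes of globally $F$-regular varieties.

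We prove that the larger group $\pistr$ is finite for every KLT singularity.

\begin{theoremA}[Theorem \ref{thm.bound}, Corollary \ref{cor.main}]
In Setup \ref{setup}, the local volume $\hvol(x,X,\Delta)$ is positive, and the canonical homomorphisms
\[
\pistr(U)\longrightarrow\piet(U)\longrightarrow\piet(S^\circ)
\]
are isomorphisms of finite groups of order at most $d^d/\hvol(x,X,\Delta)$. In particular, a single finite \'etale cover of $S^\circ$ trivializes all stratified bundles on $U$.
\end{theoremA}

\begin{remark}
The \'etale fundamental group of any big open subset of $S$ is a quotient of that of its regular locus, so it obeys the same bound. For $\pistr$ the completion is necessary. At a smooth point with a coordinate $t$, a transcendental unit $\prod_i(1+a_it^{p^i})$ defines a stratified line bundle on $S$ with infinite monodromy.
\end{remark}

\begin{remark}\label{rem.tame}
The order of $\pistr(U)$ is prime to $p$ if $p>d^d/\hvol(x,X,\Delta)$. By Theorem A and \cite{CRS}, the same holds if $d=3$ and $p>5$. It fails in general \cite{Totaro,Yasuda}. We do not prove tameness under a lower bound on $p$ depending only on $d$; see Question \ref{q.tame}.
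\end{remark}

Taking cones gives a global statement.

\begin{theoremB}[Corollary \ref{cor.fano}]
Let $(X,\Delta)$ be a projective KLT pair over $k$ with $-(K_X+\Delta)$ ample. Then $\pistr(X_{\mathrm{reg}})=\piet(X_{\mathrm{reg}})$, and this group is finite.
\end{theoremB}

\subsection{Outline of the paper}
In Section \ref{sec.prelim} we recall Canton's log discrepancy \cite{Canton} and extract valuations from filtrations compatible with the Cartier operator.

Section \ref{sec.positive} proves that the local volume is positive. This is easy given a log resolution. Resolution in positive characteristic has recently been announced (see the report \cite{JS}), but we do not rely on it. Our induction along fibrations by curves is in the spirit of \cite{Kedlaya,Temkin}, and the passage from integrality to piecewise linearity is in the spirit of \cite{KT}.

Section \ref{sec.finite} contains the main argument, and it uses Section \ref{sec.positive} only through Corollary \ref{cor.positive}. We filter the functions on the monodromy torsor by their order of vanishing along a leaf, as in algebraization theorems \cite{Bost}. We specialize this filtration to $x$, as in \cite{BL}. We then make it almost invariant by taking midpoints, an idea that comes from the convexity arguments of \cite{XZ,BLQ}. When the monodromy is infinite, the resulting filtration could be infinite along the non-$F$-regular locus, where the KLT condition says nothing. A zero estimate (Lemma \ref{lem.zero}) rules this out.

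\begin{convention}
Valuations are real and trivial on $k$, and $\Gamma_v$ is the value group of $v$. Semivaluations may take the value $\infty$ on nonzero elements. The letter $q$ denotes a power of $p$. An additive map $\theta$ is \emph{$q^{-1}$-linear} if $\theta(g^qf)=g\theta(f)$. The letter $C$ denotes constants that may change from line to line.
\end{convention}

\section{Log discrepancies and compatible filtrations}\label{sec.prelim}

\subsection{Log discrepancies}
Let $K/k$ be a finitely generated field. Any two nonzero $q^{-1}$-linear maps $K\to K$ differ by premultiplication with an element of $K$. For such a map $\theta$ and a valuation $v$, put
\[
A_\theta(v)=\sup\{v(f)/(q-1)\mid\theta(f)=1\}.
\]
Equivalently, $A_\theta(v)$ is the least $a\le\infty$ such that
\begin{equation}\label{eq.comp}
v(\theta f)+a\ge(v(f)+a)/q\qquad\text{for all }f.
\end{equation}
We have $A_{\theta(h\,\cdot)}(v)=A_\theta(v)-v(h)/(q-1)$. Also $A_{\theta^n}=A_\theta$, because \eqref{eq.comp} iterates and $\theta(f)=1$ implies $\theta^n(f^{1+q+\dots+q^{n-1}})=1$.

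For a nonzero top form $\omega$ of $K$, the Cartier operator sends $f\omega$ to $\phi_\omega(f)\omega$ for a $p^{-1}$-linear map $\phi_\omega$. Write $A_\omega=A_{\phi_\omega}$. Then $A_{h\omega}(v)=A_\omega(v)+v(h)$. For a prime divisor $E$ on a normal model, $A_\omega(\ord_E)=1+\ord_E\omega$. This observation is due to Cascini--Musta\c t\u a--Schwede; see \cite{Canton}.

In Setup \ref{setup}, shrink $X$ so that $X=\Spec R_0$ and $r(\Div\omega+\Delta)=-\Div b$ for some top form $\omega$, some $r\ge1$ and some $b\in R_0$. Then
\[
A_{X,\Delta}(v):=A_\omega(v)+v(b)/r
\]
extends the usual log discrepancy to all valuations. Put $\theta_e=\phi_\omega^e(b^{-\lfloor(p^e-1)/r\rfloor}\,\cdot)$. For $v$ centered on $X$,
\begin{equation}\label{eq.sup}
A_{X,\Delta}(v)=\sup_{e\ge1}A_{\theta_e}(v).
\end{equation}
In particular, $A_{\theta_e}(\ord_E)\le1$ for every prime divisor $E\subset X$. Hence $\theta_e(R_0)\subset R_0$, by \eqref{eq.comp} and normality.

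For $v$ centered at $x$, let $H_v(\lambda)=\dim_kR_0/\{v\ge\lambda\}$ and $\vol(v)=\liminf_{\lambda\to\infty}d!\,H_v(\lambda)/\lambda^d$. The \emph{local volume} $\hvol(x,X,\Delta)$ is the infimum of $A_{X,\Delta}(v)^d\vol(v)$ over such $v$ with $A_{X,\Delta}(v)<\infty$.

\subsection{Filtrations}
A \emph{filtration} on a ring $B$ is a function $\sF\colon B\to\mathbb R\cup\{\infty\}$ with $\sF(0)=\infty$, $\sF(1)=0$, and
\[
\sF(f-g)\ge\min\{\sF(f),\sF(g)\},\qquad \sF(fg)\ge\sF(f)+\sF(g).
\]
Its homogenization $\hat\sF(f)=\lim\sF(f^n)/n$ is a filtration with $\hat\sF\ge\sF$. We say that $\sF$ is \emph{$a$-compatible} with a $q^{-1}$-linear map $\theta\colon B\to B$ if it satisfies \eqref{eq.comp}.

\begin{lemma}\label{lem.shilov}
Let $\sF$ be a filtration on an $\mathbb F_p$-algebra $B$.
\begin{enumerate}
\item[(a)] If $\sF$ is $a$-compatible with $\theta$ and $g\in\theta(B)$, there is $C$ with $\sF(g^2h)\ge\hat\sF(h)-C$ for all $h$.
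\item[(b)] Let $\Theta$ be a set of maps, each $q^{-1}$-linear for some $q$, such that
\begin{equation}\label{eq.weak}
\hat\sF(\theta^nf)+a\ge(\sF(f)+a)/q^n\qquad(\theta\in\Theta,\ n\ge1,\ f\in B).
\end{equation}
This holds, for example, if $\sF$ is $a$-compatible with $\Theta$. Then $\hat\sF$ is $a$-compatible with $\Theta$. If $\hat\sF$ is finite and additive on a multiplicative set $\Sigma$, there is an $a$-compatible semivaluation $u\ge\hat\sF$ that agrees with $\hat\sF$ on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g=\theta(f)$, then $\theta(fg^{q-2}\cdot g^2)=g^2$. Therefore
\[
g^2h=\theta^n\bigl((fg^{q-2})^{(q^n-1)/(q-1)}g^2h^{q^n}\bigr).
\]
Letting $n\to\infty$ gives (a). For $h=1$, the same limit and \eqref{eq.weak} give
\[
2\hat\sF(g)+a\ge\bigl(\hat\sF(f)+(q-2)\hat\sF(g)\bigr)/(q-1)
\]
whenever $\hat\sF(g)<\infty$. This is the compatibility of $\hat\sF$.

Let $\sG$ be a homogeneous compatible filtration that is finite and additive on $\Sigma$. Put $\sG_\Sigma(f)=\sup_{h\in\Sigma}(\sG(fh)-\sG(h))$. This is a homogeneous filtration above $\sG$, and it is compatible because $\theta(f)h=\theta(fh^q)$. Each $h\in\Sigma$ is multiplicative for it, in the sense that $\sG_\Sigma(fh)=\sG_\Sigma(f)+\sG(h)$ for all $f$. Elements multiplicative for $\sG$ remain so, with the same value.

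By Zorn's lemma, there is a maximal homogeneous compatible filtration $u\ge\hat\sF_\Sigma$ for which the elements of $\Sigma$ are multiplicative with their given values. If $u(h)<\infty$, the construction above for the powers of $h$ shows that $h$ is multiplicative for $u$. Thus $u$ is a semivaluation.
\end{proof}

\begin{lemma}\label{lem.kernel}
Let $\theta\ne0$ be $q^{-1}$-linear on $K$, and let $B\subset K$ be a $\theta$-stable $k$-subalgebra with fraction field $K$. There is $0\ne c\in B$ such that every $a$-compatible semivaluation $u$ on $B$ with $u(c)<\infty$ is a valuation with $A_\theta(u)\le a$. If $B$ is smooth and $\theta=\phi_\omega$ for a generator $\omega$ of $\omega_B$, we may take $c=1$.
\end{lemma}

\begin{proof}
Choose a finitely generated $B'\subset B$ with fraction field $K$. Choose $c\in B'$ such that $B'_c$ is regular and $\theta$ generates its $q^{-1}$-linear maps. Then $u$ extends compatibly to $B_c$. Regular rings are strongly $F$-regular, so for $0\ne f\in B'_c$ there are $n$ and $g\in B'_c$ with $\theta^n(gf)=1$. Hence $u(f)\le(q^n-1)a-u(g)$. Every nonzero ideal of $B$ contains a nonzero element of $B'$, so $u$ is a valuation. The inequality \eqref{eq.comp} extends to fractions $f/g=fg^{q-1}/g^q$.
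\end{proof}

\section{Positivity of the local volume}\label{sec.positive}

A valuation is \emph{divisorial} if it is a positive multiple of some $\ord_E$. The KLT hypothesis concerns only such valuations. The theorem of this section lets us pass to all valuations.

\begin{setup}\label{setup.min}
Let $k\subset F_0\subset K$ be finitely generated fields, and let $\omega$ be a nonzero top form of $K$. Let $w_0$ be a divisorial valuation of $F_0$ with value group $\mathbb Z$. Let $h=(h_j)$ be a finite family in $K^\times$ containing a separating transcendence basis $x_1,\dots,x_n$ of $K/F_0$. Let $\Xi$ be a continuous piecewise affine function with finitely many pieces and rational coefficients. For extensions $w$ of $w_0$ to $K$, set
\[
\Phi(w)=A_\omega(w)+\Xi(w(h)).
\]
Assume that $\Phi(w)\ge\max_j|w(h_j)|-C$ for all such $w$.
\end{setup}

\begin{theorem}\label{thm.min}
In Setup \ref{setup.min}, the infimum of $\Phi$ is attained by a divisorial valuation.
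\end{theorem}

Put $F_i=F_0(x_1,\dots,x_i)$. Choose a smooth finitely generated $k$-algebra $B$ with fraction field $K$ such that $\omega$ generates $\omega_B$, and such that $B$ contains the $h_j^{\pm1}$ and field generators of $F_0$. Fix generators of $B$ that include the $h_j^{\pm1}$.

On the localization $B_i=F_i\cdot B$, let $\deg$ be the degree in these generators, with coefficients in $F_i$. Then $\dim_{F_i}\{\deg\le\lambda\}=O(\lambda^{n-i})$. Reducing exponents modulo $p$ shows that $-\deg$ is $\gamma$-compatible with $\phi=\phi_\omega$ for some $\gamma\ge1$.

We say that a valuation is \emph{Gauss in $Q$ with value $s$} over $F_i$ if it sends $\sum a_jQ^j$, with $a_j\in F_i$, to the minimum of the values of the $a_j$ plus $js$.

\subsection{The graded field of a divisorial valuation}
Let $w$ be a divisorial extension of $w_0$, and write $\tilde f$ for the initial form of $f$. Let $\tilde K$ and $\tilde F_i$ be the fraction fields of $\gr_wK$ and $\gr_wF_i$. Put $\tilde B_i=\tilde F_i\cdot\gr_wB$.

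Choose a uniformizer $\pi$, and units $y=(y_l)$ lifting a separating transcendence basis of the residue field $\kappa$. The completion of $K$ is $\kappa((\pi))$, with $k(y)\subset\kappa$. Write $\omega=g\omega_1$, where $\omega_1=d\log\pi\wedge dy$. Then
\begin{equation}\label{eq.cartier}
\phi_{\omega_1}\Bigl(\sum a_j\pi^j\Bigr)=\sum\phi_{dy}(a_{pj})\pi^j.
\end{equation}
Put $\tilde\omega=\tilde g\,d\log\tilde\pi\wedge d\tilde y$ and $\tilde\phi=\phi_{\tilde\omega}$. By \eqref{eq.cartier}, $\tilde\phi(\tilde f)$ is either zero or the initial form of $\phi(f)$. In particular, $\tilde\phi$ preserves $\tilde B_i$.

\begin{definition}
A \emph{gauge} on $\tilde B_i$ is a function $\delta\colon\tilde B_i\smallsetminus0\to[0,\infty)$ that vanishes on $\tilde F_i^\times$, satisfies $\delta(\tilde h_j^{\pm1})\le1$, and is such that $-\delta$ is a filtration $1$-compatible with some power of $\tilde\phi$. Put
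\[
\vol(\delta)=\liminf_{\lambda\to\infty}\lambda^{i-n}\dim_{\tilde F_i}\{\delta\le\lambda\}.
\]
Let $\mathcal V(\delta)$ be the set of valuations $u\ge-\delta$ of $\tilde K$ with $A_{\tilde\omega}(u)\le1$. It contains the trivial valuation. Put $\delta^*=\sup_{u\in\mathcal V(\delta)}(-u)$.
\end{definition}

The \emph{standard gauge} $\delta_0$ is defined by letting $\{\delta_0\le\lambda\}$ be the $\tilde F_i$-span of the $\tilde f$ with $\deg f\le\gamma\lambda$. Its volume is bounded above independently of $w$.

\begin{lemma}\label{lem.gauge}
Let $\delta$ be a gauge on $\tilde B_i$.
\begin{enumerate}
\item[(a)] The function $\delta^*\le\delta$ is a homogeneous gauge with the same volume.
\item[(b)] Suppose that every gauge on $\tilde B_{i+1}$ has volume at least $c_0$. If $z\in\tilde B_i\cap\tilde F_{i+1}$ is transcendental over $\tilde F_i$, and $\delta^*(z)\le\beta$ with $\beta>0$, then
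\[
\vol(\delta)\ge c_0\,[\tilde F_{i+1}:\tilde F_i(z)]\,\beta^{-1}(4+2\beta)^{-n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Only the volume needs proof. Take $c$ as in Lemma \ref{lem.kernel}, and let $\hat\delta$ be the homogenization of $\delta$. For $f\neq0$, Lemma \ref{lem.shilov}(b) applied to the powers of $cf$ gives $u\in\mathcal V(\delta)$ with $-u(cf)=\hat\delta(cf)$. So $\hat\delta(cf)\le\delta(c)+\delta^*(f)$. By Lemma \ref{lem.shilov}(a), multiplication by a fixed nonzero element embeds $\{\delta^*\le\lambda\}$ in $\{\delta\le\lambda+C\}$.

(b) We may assume $\delta=\delta^*$. Put $W_\lambda=\{\delta\le\lambda\}$ and $W'_\lambda=\tilde F_{i+1}W_\lambda$. Choose a basis $e_1,\dots,e_m\in\tilde B_i$ of $\tilde F_{i+1}/\tilde F_i(z)$. Every element of $W'_\lambda$ is a sum of terms $a^qz^je_lf$, with $a\in\tilde F_{i+1}$, $0\le j<q$ and $f\in W_\lambda$. Hence the filtration defined by $W'$ is $(2+\beta)$-compatible with a high power of $\tilde\phi$. Dividing it by $2+\beta$ gives a gauge on $\tilde B_{i+1}$.

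Finally, take elements of $W_\lambda$ that are independent over $\tilde F_{i+1}$, and multiply them by the $z^je_l$ with $j\le\lambda/\beta$. This gives
\[
\dim_{\tilde F_i}W_{2\lambda+C}\ge m(\lambda/\beta)\dim_{\tilde F_{i+1}}W'_\lambda.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem.deform}
Let $u$ be a valuation of $\tilde K$ that is trivial on $\tilde F_i$, and let $Q\in K^\times$ satisfy $u(\tilde Q)\ne0$. For small $\sigma>0$ there are valuations $w^\sigma$ of $K$ such that:
\begin{enumerate}
\item for each $f\in K^\times$, we have $w^\sigma(f)=w(f)+\sigma u(\tilde f)$ once $\sigma$ is small enough;
\item $A_\omega(w^\sigma)\le A_\omega(w)+\sigma A_{\tilde\omega}(u)$;
\item $w^\sigma$ agrees with $w$ on $F_i$ and is Gauss in $Q$ over $F_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w^\sigma(\sum a_j\pi^j)=\min_j\bigl(jw(\pi)+\sigma u(a_j\tilde\pi^j)\bigr)$. This is a valuation on the ring of series for which these terms tend to $\infty$. Elements of $K$ are separable algebraic over $k(y,\pi)$. By the implicit function theorem, their coefficients satisfy $u(a_j)\ge-C|j|-C$. So this ring contains $B$ for small $\sigma$, and $w^\sigma$ defines a valuation of $K$.

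The leading term of a given series dominates for small $\sigma$, which gives (1). Statement (2) follows from \eqref{eq.cartier} and from (1) applied to $g$.

For (3), let $z\subset F_i$ be units lifting a transcendence basis of its residue field, and let $\pi'\in F_i$ be a uniformizer. The pairs of values $(w,u)$ of $\pi'$ and $Q$ are linearly independent, and $u$ is trivial on $k(\tilde z)$. So the $w^\sigma$-initial forms of $z,\pi',Q$ are algebraically independent for small $\sigma$. Thus $w^\sigma=w$ on $k(z,\pi')$, and $w^\sigma$ is Gauss in $Q$ over the finite extension $F_i$ of that field. There are only finitely many extensions of $w|_{k(z,\pi')}$ to $F_i$, so (1) forces $w^\sigma=w$ on $F_i$.
\end{proof}

\subsection{Moving a valuation}
Now let $w$ be any extension of $w_0$ such that $A_\omega(w)<\infty$ and $w|_{F_i}$ is divisorial. For $t>0$, define a filtration on $B_i$ by
\[
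\sF_t(f)=\sup_{f=\sum f_j}\ \min_j\,\bigl(w(f_j)-t\deg f_j\bigr).
\]
It satisfies $\sF_t\le w$, with equality on $F_i$, and it is $(A_\omega(w)+\gamma t)$-compatible with $\phi$. Let $\hat B_t$ be the completion of $B_i$ for $\sF_t$. Its Berkovich spectrum $Y_t$ is the set of semivaluations $u\ge\sF_t$, and $\hat\sF_t=\min_{u\in Y_t}u$. By definition,
\begin{equation}\label{eq.initial}
\sF_t(f)>w(f)-t\lambda\ \Longrightarrow\ f\text{ has the initial form of an element of degree}<\lambda.
\end{equation}

\begin{lemma}\label{lem.move}
The ring $\hat B_t$ embeds in the $w$-completion of $K$. Let $Q\in F_i[x_{i+1}]$ be nonconstant, and let $s\neq w(Q)$ lie in the closed interval between $w(Q)$ and $u(Q)$ for some $u\in Y_t$. Then there is a valuation $w'\in Y_t$, Gauss in $Q$ with value $s$, such that
\[
\Phi(w')\le\Phi(w)+Ct+s-\hat\sF_t(Q).
\]
The constant $C$ does not depend on $w,Q,s,t$.
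\end{lemma}

\begin{proof}
Suppose that $f=\sum f_j\in\hat B_t$, where $w(f_j)-t\deg f_j\to\infty$, has $w(f)=\infty$. Given $N$, choose $\lambda$ bounding the degrees of the terms with $w(f_j)-t\deg f_j<N$. Let $f'$ be the finite sum of the terms with $\deg f_j\le\lambda$ and $w(f_j)<N+t\lambda$. Then $\sF_t(f-f')\ge N$ and $w(f')=w(f-f')\ge N+t\lambda$. Hence $\sF_t(f')\ge N$ as well. As $N$ is arbitrary, $f=0$.

So $\hat B_t$ is a domain. The spectrum of a Banach algebra without nontrivial idempotents is connected \cite[\S7.4]{Berkovich}. In the Berkovich line with coordinate $Q$, the Gauss point of value $s$ is the boundary of each of the sets $\{u(Q)<s\}$ and $\{u(Q)>s\}$. Hence some $u_0\in Y_t$ lies over this point.

Put $\sG(f)=\sup\min_j(\hat\sF_t(f_j)+js)$, the supremum being over expressions $f=\sum f_jQ^j$. Since $\sG\le u_0$, it restricts to the Gauss valuation on $F_i[Q]$. The identity $\phi(fQ^{pj+l})=Q^j\phi(fQ^l)$, for $0\le l<p$, shows that $\sG$ is compatible with constant $A_\omega(w)+\gamma t+s-\hat\sF_t(Q)$. Apply Lemmas \ref{lem.shilov}(b) and \ref{lem.kernel} with $\Sigma=F_i[Q]\smallsetminus0$ to get $w'$. Finally, $|w'(h_j)-w(h_j)|\le t$ and $\Xi$ is Lipschitz.
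\end{proof}

\subsection{Proof of Theorem \ref{thm.min}}
We use the following facts from MacLane's theory \cite{MacLane}. Fix a divisorial valuation $\nu_0$ of $F_i$ extending $w_0$. Let $Q\in F_i[x_{i+1}]$ be monic of polynomial degree $m$ and irreducible over the completion of $F_i$. For $s\in\mathbb Q$, there is a unique extension $\nu_{Q,s}$ of $\nu_0$ to $F_{i+1}$ that is Gauss in $Q$ with value $s$. It is divisorial, and $[\gr F_{i+1}:\gr F_i(Q)]=m$. The divisorial valuations below it on $F_i[x_{i+1}]$ are the $\nu_{Q,s'}$ with $s'<s$. Every divisorial extension $\nu$ of $\nu_0$ is some $\nu_{Q,s}$. If $Q$ has minimal degree with this property, then
\begin{equation}\label{eq.maclane}
\Gamma_{\nu_{Q,s'}}\subset\Gamma_\nu+\mathbb Zs'\qquad\text{for $s'<s$ close to $s$}.
\end{equation}

Let $\Psi_i(\nu)$ be the infimum of $\Phi$ over all extensions to $K$ of a valuation $\nu$ of $F_i$. We prove the following statement by descending induction on $i$.

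\smallskip
\noindent$(H_i)$ \emph{There are an integer $M_i\ge1$ and $c_i>0$ with the following property. For every divisorial $\nu$ on $F_i$ extending $w_0$, the infimum $\Psi_i(\nu)$ is attained by a divisorial $w$ such that $M_i\Gamma_w\subset\Gamma_\nu$ and every gauge on $\tilde B_i$ has volume at least $c_i$.}
\smallskip

The theorem follows from $(H_0)$, and $(H_n)$ holds because $K/F_n$ is finite. Assume $(H_{i+1})$ and write $\Psi=\Psi_{i+1}$. There is an integer $M$ such that $M\Psi(\nu)\in\Gamma_\nu$ for all divisorial $\nu$. Fix $\nu_0$ as above. All valuations of $F_{i+1}$ and $K$ below extend $\nu_0$. The constants in Claims \ref{cl.pl} and \ref{cl.record} do not depend on $\nu_0$.

\begin{claim}\label{cl.div}
The number $\Psi_i(\nu_0)$ is the infimum of $\Psi(\nu)$ over divisorial $\nu$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\Phi(w)<\infty$ and $t>0$. It suffices to find $Q\in F_i[x_{i+1}]$ with $\hat\sF_t(Q)<w(Q)$. Indeed, we then apply Lemma \ref{lem.move} with a rational $s$ slightly above $\hat\sF_t(Q)$, and let $t\to0$.

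Suppose there is no such $Q$. Since $1\in\phi(B)$, Lemma \ref{lem.shilov}(a) gives $\sF_t\ge w-C$ on $F_i[x_{i+1}]$. By \eqref{eq.initial}, $\gr_wF_i[x_{i+1}]$ has finite rank over $\gr_wF_i$. Choose $D$ larger than the degrees of polynomials lifting a basis. Cancelling initial forms successively, starting from $x_{i+1}^D$, produces monic polynomials of degree $D$ with arbitrarily large value.

On the other hand, a $p$-basis of $F_i$ together with $x_{i+1}$ extends to a $p$-basis of $K$. For $q>D$, taking the coefficient of the monomial $x_{i+1}^D$ defines a $q^{-1}$-linear map $\theta$ that sends all these polynomials to $1$. So $A_\theta(w)=\infty$, which contradicts $A_\omega(w)<\infty$.
\end{proof}

Call a divisorial $\nu$ a \emph{record} if $\Psi(\nu')>\Psi(\nu)$ for every divisorial $\nu'<\nu$.

\begin{claim}\label{cl.pl}
For $Q$ of degree $m$ as above, the function $\psi(s)=\Psi(\nu_{Q,s})$ attains its minimum on $\mathbb Q$ at a record. The ramification index of this record over $\nu_0$ is bounded in terms of $m$.
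\end{claim}

\begin{proof}[Proof of claim]
We first show that $\psi$ is Lipschitz, with constant depending only on $m$. Take $w$ over $\nu_{Q,s_0}$ as in $(H_{i+1})$. Since $\vol(\delta_0)$ is bounded above, Lemma \ref{lem.gauge}(b) gives a uniform $\beta_0>0$ with $\delta_0^*(\tilde Q)\ge\beta_0$. The same bound holds for $\tilde Q^{-1}$ if that element lies in $\tilde B_i$. By \eqref{eq.initial}, we have $\hat\sF_t(f)\le w(f)-t\delta_0^*(\tilde f)$ on $\hat B_t$.

Given $s\ne s_0$, put $t=|s-s_0|/\beta_0$. If $s<s_0$, then $\hat\sF_t(Q)\le s$, so some $u\in Y_t$ has $u(Q)\le s$. If $s>s_0$, then some $u\in Y_t$ has $u(Q)\ge s$. Indeed, this is clear if $Q$ is not a unit of $\hat B_t$, and otherwise $\hat\sF_t(Q^{-1})\le-s$. Since $\hat\sF_t(Q)\ge s_0-tm$, Lemma \ref{lem.move} gives the Lipschitz bound.

Write $\Gamma_{\nu_0}=\epsilon\mathbb Z$ and $\chi(s)=m!\,M\psi(\epsilon s)/\epsilon$. Then $\chi(a/b)\in\frac1b\mathbb Z$, and $\chi$ is $L$-Lipschitz for an integer $L$ depending on $m$. Let $a/b<a'/b'$ be Farey neighbors with $\max(b,b')>2L$. At their mediant, $\chi$ differs from its linear interpolation by $j/(b+b')$ for an integer $j$. The Lipschitz bound gives $|j|\le2L/\max(b,b')$, so $j=0$. By repeated subdivision, $\chi$ is affine between consecutive Farey fractions of order $4L$.

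By the assumption in Setup \ref{setup.min}, $\chi$ is bounded below and tends to $\infty$ as $s\to-\infty$. Its values at these Farey fractions lie in a discrete set. So it has a leftmost minimizer, which has denominator at most $4L$ and gives a record.
\end{proof}

\begin{claim}\label{cl.record}
There is $c_i>0$ with the following property. Let $\nu=\nu_{Q,s}$ be a record, with $Q$ of minimal degree $m$, and let $w$ over $\nu$ be as in $(H_{i+1})$. Then every gauge $\delta$ on $\tilde B_i$ has volume at least $c_im$. In particular, $m$ is bounded.
\end{claim}

\begin{proof}[Proof of claim]
Write $\Gamma_\nu=\epsilon\mathbb Z$. By \eqref{eq.maclane} and integrality, for large integers $N$ we have
\[
\psi(s-\epsilon/N)-\psi(s)\ge\epsilon/(MN).
\]
Suppose that $u\in\mathcal V(\delta)$ has $u(\tilde Q)=-\beta<0$. Note that $|u(\tilde h_j)|\le1$. Lemma \ref{lem.deform} with $\sigma=\epsilon/(N\beta)$ therefore bounds the left side by $C\sigma$. So $\beta\le CM$, and hence $\delta^*(\tilde Q)\le CM$. Now apply Lemma \ref{lem.gauge}(b) with $z=\tilde Q$. Taking $\delta=\delta_0$ bounds $m$.
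\end{proof}

Start with any divisorial $\nu$. Claim \ref{cl.pl} replaces it by a record without increasing $\Psi$. By Claim \ref{cl.record}, this record is defined by a polynomial of bounded degree. A second use of Claim \ref{cl.pl} gives a record of bounded ramification index, again without increasing $\Psi$. The values of $\Psi$ on such records form a discrete set that is bounded below. By Claim \ref{cl.div}, one of them attains $\Psi_i(\nu_0)$. Together with Claim \ref{cl.record}, this proves $(H_i)$.\qed

\begin{corollary}\label{cor.positive}
In Setup \ref{setup}, for every $0\ne g\in R_0$ there is $C$ such that $v(g)\le C\,A_{X,\Delta}(v)$ for all valuations $v$ centered on $X$. Moreover, $\hvol(x,X,\Delta)>0$.
\end{corollary}

\begin{proof}
Replacing $g$ by a multiple, we may assume that $b$ divides $g$ and that $R_0[1/g]$ is smooth with generating form $\omega$. Then $1\in\phi_\omega(R_0[1/g])$, so $A_{X,\Delta}(v)\ge0$ whenever $v(g)=0$. If the inequality fails, there are thus $v_i$ centered on $X$ with $v_i(g)=1$ and $A_{X,\Delta}(v_i)<1/i$. A pointwise limit point $v$ is a semivaluation with $v(g)=1$ that is $0$-compatible with all $\theta_e$. Lemma \ref{lem.kernel} applies with $c=g$. So $v$ is a valuation with $A_{X,\Delta}(v)\le0$.

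Let $z\subset R_0$ lift a transcendence basis of the residue field at the center of $v$. After adding suitable elements of $g^pR_0$ to $z$ and $g$, the forms $dz,dg$ are independent. Put $F_0=k(z,g)$. Then $K/F_0$ is separable, and $w_0=v|_{F_0}$ is the $g$-adic valuation.

Evaluate on the generators of $R_0$ the minimal polynomials over $k(z)$ of their residues. This gives finitely many $f_j\in K^\times$ with $v(f_j)>0$ such that $R_0$ is integral over $k(z)[f_j]$. Every extension $w$ of $w_0$ with all $w(f_j)>0$ is centered on $X$.

Let $h$ consist of the $f_j$, the element $b$, a separating transcendence basis of $K/F_0$, and an element of $\phi_\omega^{-1}(1)$. Then $A_{X,\Delta}(w)\ge-C\max|w(h_j)|$. Choose a rational box $\Box$ containing $v(h)$ on which the $f_j$-coordinates are positive. For a large integer $N$, the function
\[
\Phi(w)=A_{X,\Delta}(w)+N\operatorname{dist}_\infty(w(h),\Box)
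\]
satisfies Setup \ref{setup.min}, and it is positive whenever some $w(f_j)\le0$. As $\Phi(v)\le0$, Theorem \ref{thm.min} gives a divisor over $X$ with nonpositive log discrepancy. This contradicts the KLT hypothesis.

For the last statement, choose a separating transcendence basis $t_1,\dots,t_d\in R_0$. By the first part, $A_{dt}(v)\le C\,A_{X,\Delta}(v)$. Let $f\in k[t]$ have degree $D\geq1$, and let $ND<q=p^e$. For a suitable monomial $t^\alpha$, the element $\phi_{dt}^e(t^\alpha f^N)$ is a nonzero constant. Thus $Nv(f)\le(q-1)A_{dt}(v)$, and in the limit $v(f)\le D\,A_{dt}(v)$. Counting polynomials gives $\vol(v)\ge A_{dt}(v)^{-d}$. Hence $\hvol(x,X,\Delta)\ge C^{-d}$.
\end{proof}

\section{Finiteness of local stratified fundamental groups}\label{sec.finite}

We return to Setup \ref{setup}. By Cartier descent, stratified bundles on $U$ are the $\sO_U$-coherent modules over $\mathcal D_U=\bigcup_q\mathcal End_{\sO_U^q}(\sO_U)$. They form a Tannakian category over $\bigcap_qR^q=k$. The subcategory generated by one bundle has a fiber functor over $k$ \cite[6.20]{Deligne}. It is therefore the category of representations of an affine algebraic group scheme $G$, the \emph{monodromy group} of the bundle.

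As in \cite{dS}, the group $G$ is smooth. Indeed, Frobenius pullback is an equivalence on stratified bundles, so subrepresentations of Frobenius twists are Frobenius twists of subrepresentations. Hence the proper ideal $\{a\in k[G]\mid a^p=0\}$ is translation invariant, and so it is zero.

\begin{theorem}\label{thm.bound}
The monodromy group $G$ of every stratified bundle on $U$ satisfies $\dim_kk[G]\le d^d/\hvol(x,X,\Delta)$.
\end{theorem}

\subsection{The leaf filtration}
Let $m=\dim G$, and let $P\to U$ be the $G$-torsor given by the forgetful fiber functor. Its structure sheaf is the stratified algebra attached to $k[G]$. Since $k[G]^G=k$, the regular quasi-affine scheme $P$ is connected. So $\sS=\Gamma(P,\sO_P)$ is a domain. It carries commuting actions of $G$ and of $\mathcal D_R=\bigcup_q\End_{R^q}(R)$.

Fix a subspace $W\subset k[G]$ of finite dimension $N$ that contains $1$, generates $k[G]$, and is stable under inversion and under left and right translation. Such subspaces exhaust $k[G]$, so it suffices to bound $N$.

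Let $W^j$ be the span of the $j$-fold products, with $W^0=k$. Let $V_j\subset\sS$ consist of the $f$ such that $g\mapsto f(yg)$ lies in $W^j$ for all points $y$ of $P$. This is the module of sections of the stratified bundle attached to $W^j$. It is finite over $R$, of rank $\dim W^j$, and stable under $G$ and $\mathcal D_R$. Moreover, $V_0=R$, $V_j\subset V_{j+1}$ and $V_iV_j\subset V_{i+j}$.

Choose a local $k$-algebra homomorphism $\iota\colon R\to k[[\varpi]]$ whose generic point lies in $U$. After a finite extension, this point lifts to $y\in P(k((\varpi)))$. Taylor expansion at this point is the homomorphism
\[
R\to\varprojlim_qR\otimes_{R^q,\iota}k((\varpi))\cong k((\varpi))[[t_1,\dots,t_d]].
\]
The stratification and $y$ trivialize $P$ over this ring. Expanding also at the identity of $G$, in coordinates $z_1,\dots,z_m$, we get
\[
\tau\colon\sS\to k((\varpi))[[t]]\otimes_kk[G]\to k((\varpi))[[t,z]].
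\]
The leaf through $y$ is $\{z=0\}$. An operator in $\End_{R^q}(R)$ extends to an operator on the target that is linear over $k((\varpi))[[t^q,z]]$. Also, $\tau$ is the Taylor expansion on $P$ at $y$. In particular, it sends a local $p$-basis of $P$ to a coordinate system, up to constant terms.

Let $\sO$ be the perfection of $k[[\varpi]]$, and extend $\tau$ linearly to $\sS\otimes_k\sO$. For an integer $\Lambda\ge d$, let $\ord_\Lambda$ be the order of a power series when each $t_i$ has weight $1$ and each $z_i$ has weight $\Lambda$. For $f\in V_j$, define
\[
\sL_j(f)=\sup\{\ord_\Lambda\tau(f')\mid f'\in V_j\otimes_k\sO\text{ reduces to }f\}.
\]
These functions depend on $\Lambda$. For $0\le\lambda\le\Lambda$, we have
\begin{equation}\label{eq.count}
\dim_kV_1/\{\sL_1\ge\lambda\}\le\#\{\alpha\in\mathbb N^d\mid|\alpha|<\lambda\}.
\end{equation}
Indeed, the quotient on the left is the special fiber of a torsion-free $\sO$-module whose rank is at most the right side. The point of \eqref{eq.count} is that the right side does not involve $N$.

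\begin{lemma}\label{lem.chevalley}
Fix $l$ and $n$. For all large $\Lambda$, every $f\in V_l$ with $\sL_l(f)\ge\Lambda$ lies in $\m^nV_l$.
\end{lemma}

\begin{proof}
Since $V_l$ is finite over each $R^q$, its Taylor coefficients of any given order are bounded in $k((\varpi))$. So $\tau$ extends to the finite $R[[\varpi]]$-module $V_l[[\varpi]]$. Let $J_\lambda$ be the submodule of those $f$ with $\tau(f)|_{z=0}\in(t)^\lambda$.

It suffices to prove that $J=\bigcap J_\lambda$ is zero. Chevalley's lemma for the complete ring $R[[\varpi]]$ then gives $J_\Lambda\subset(\m,\varpi)^nV_l[[\varpi]]$ for large $\Lambda$. If $\sL_l(f)\ge\Lambda$, then $f$ lifts to $J_\Lambda$: take a lift over $\sO$ and keep only the integral powers of $\varpi$.

The map $R[[\varpi]]\to k((\varpi))[[t]]$ is injective. To see this, localize at the kernel of $R[[\varpi]]\to k[[\varpi]]$. We get a local domain of dimension $d$ whose completion surjects onto the $d$-dimensional target. Therefore, if $J$ has rank $\rho$, its image in $k((\varpi))[[t]]\otimes W^l$ spans a module of rank $\rho$.

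The module $J$ is stable under $\mathcal D_R$, and $V_l[[\varpi]]/J$ has no $\varpi$-torsion. Hence $J/\varpi^aJ$ is a $\mathcal D_R$-submodule of $V_l\otimes_kk[\varpi]/\varpi^a$, of rank $a\rho$ over $R$. Its saturation on $U$ is a stratified subbundle. This corresponds to a subrepresentation $W'_a\subset W^l\otimes_kk[\varpi]/\varpi^a$ of dimension $a\rho$. The transition maps are surjective. So $W'=\varprojlim W'_a$ is a $k[[\varpi]]$-submodule of $W^l[[\varpi]]$ of rank $\rho$, stable under left translation.

Let $f=\sum f_i\varpi^i\in J$, and let $\xi=\sum\xi_i\varpi^i$ be a linear form vanishing on $W'$. Then $\sum_{i+i'=a}\xi_i(\tau f_{i'})=0$ for every $a$. Multiplying by $\varpi^a$ and summing gives $\xi(\tau f)=0$. Thus $\tau(J)$ lies in $k((\varpi))[[t]]\otimes_{k[[\varpi]]}W'$, and it spans a submodule of full rank.

Evaluation at $1\in G$ kills $\tau(J)$, so it kills $W'$. By translation invariance, $W'=0$. Hence $\rho=0$ and $J=0$.
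\end{proof}

\subsection{A zero estimate}
Fix a valuation $w$ of the fraction field of $\sS$ with $w(R)\ge0$ and $w(\m)\ge1$.

\begin{lemma}\label{lem.zero}
For each $\eta>0$ there is $j_0$ such that, for all large $\Lambda$, all $j\ge j_0$ and all $f\in V_j$,
\[
\sL_j(f)>\eta\Lambda j\quad\Longrightarrow\quad w(gf)>j\ \text{ for all }g\in G(k).
\]
\end{lemma}

\begin{proof}
We use a Cartier operator on $P$ to reduce to the fixed degree of Lemma \ref{lem.chevalley}. Choose a $p$-basis $y_1,\dots,y_{d+m}\in\sS$ of the fraction field. Let $\phi$ be the $p^{-1}$-linear map that takes the coefficient of $\prod y_i^{p-1}$. Choose $0\ne\beta\in\sS$ such that $\psi=\phi(\beta^{p-1}\,\cdot)$ preserves $\sO_P$.

On a finite affine cover of $U$, the $V_j$ define the degree filtration of a finitely generated algebra. So $\psi(V_j)\subset V_{\lceil j/p\rceil+C}$ for all $j$. Note also that $\psi^e(\beta f)=\beta\phi^e(f)$. For $q=p^e$ and $f\in V_j$, we obtain
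\begin{equation}\label{eq.expand}
\beta^qf=\sum_{\alpha\in[0,q)^{d+m}}y^\alpha f_\alpha^q,\qquad
f_\alpha=\psi^e(\beta y^{q-1-\alpha}f)\in V_{\lceil j/q\rceil+C_0},
\end{equation}
with $C_0$ independent of $j$ and $q$.

The map $f\mapsto f_\alpha$ is a $q^{-1}$-linear endomorphism of $\sO_P$. It extends to $\sS\otimes_k\sO$ by taking $q$-th roots in $\sO$. Through $\tau$, it extends to a $q^{-1}$-linear endomorphism of the power series ring over the fraction field of $\sO$. Expanding in monomials with exponents less than $q$ shows that
\[
\sL_{\lceil j/q\rceil+C_0}(f_\alpha)\ge\sL_j(f)/q-d-m\Lambda.
\]

Choose an integer $j_0\ge(m+2)/\eta$ and put $l=pj_0+C_0$. Given $j\ge j_0$, choose $q$ with $j_0\le j/q<pj_0$. If $\sL_j(f)>\eta\Lambda j$, then $\sL_l(f_\alpha)\ge\Lambda$ for all $\alpha$. By Lemma \ref{lem.chevalley}, $f_\alpha\in\m^nV_l$, where $n$ can be made arbitrarily large by increasing $\Lambda$.

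The valuation $w$ is bounded below on the $G$-stable finite module $V_l$. It takes finitely many values on the $G$-translates of $\beta$ and of the $y_i$, as these span a finite-dimensional space. So \eqref{eq.expand} gives $w(gf)\ge q(n-C_1)$, with $C_1$ independent of $\Lambda,j,f,g$. Take $n>C_1+pj_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.bound}}
Fix $\eta,\sigma>0$. Take $j_0$ and a large $\Lambda$ as in Lemma \ref{lem.zero}, and put $s=\sigma/\Lambda$. Call a family $\sF=(\sF_j\colon V_j\to[0,\infty])_{j\ge0}$ \emph{admissible} if its superlevel sets are $k$-subspaces and:
\begin{enumerate}
\item[(A1)] $\sF_{i+j}(ff')\ge\sF_i(f)+\sF_j(f')$, and $\sF_0\ge1$ on $\m$;
\item[(A2)] $\sF_j(Df)\ge\sF_j(f)-d(q-1)$ for all $D\in\End_{R^q}(R)$;
\item[(A3)] if $j\ge j_0$ and $\sF_j(f)>\eta\Lambda j$, then $w(gf)>j$ for all $g\in G(k)$.
\end{enumerate}
The family $\sL$ is admissible. For (A1), lift $f\in\m$ to $f-\iota(f)$. Condition (A2) holds because $D$ is linear over $k((\varpi))[[t^q,z]]$. Condition (A3) is Lemma \ref{lem.zero}.

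Translates of admissible families by $G(k)$ are admissible. So is the \emph{midpoint} $\sF''$ of two admissible families $\sF$ and $\sF'$, defined by
\[
\sF''_j(f)=\sup_{f=\sum f_l}\ \min_l\ \tfrac12\bigl(\sF_j(f_l)+\sF'_j(f_l)\bigr).
\]
Here (A1) and (A2) are checked term by term. For (A3), if $\sF''_j(f)>\eta\Lambda j$, then $f$ is a sum of elements each of which satisfies the hypothesis of (A3) for $\sF$ or for $\sF'$.

Put
\[
H_\sF(\lambda)=\dim_kV_1/\{\sF_1\ge\lambda\},\qquad
Z(\sF)=s\int_0^\Lambda e^{-s\lambda}H_\sF(\lambda)\,d\lambda.
\]
By \eqref{eq.count}, we have $Z(\sL)\le(1-e^{-s})^{-d}$.

\begin{claim}\label{cl.invariant}
There is an admissible $\sF$ with $Z(\sF)\le(1-e^{-s})^{-d}$ such that
\[
\sF_1(gf)\ge\min\{\sF_1(f),\Lambda\}-1\qquad\text{for all }f\in V_1,\ g\in G(k).
\]
\end{claim}

\begin{proof}[Proof of claim]
Choose an admissible $\sF$ with $Z(\sF)\le Z(\sL)$ and with $Z(\sF)$ within $\epsilon$ of the infimum of $Z$. Let $\sF'$ be any translate of $\sF$, and let $\sF''$ be the midpoint.

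The truncations $\min(\sF_1,\Lambda)$ and $\min(\sF'_1,\Lambda)$ descend to the finite-dimensional space $V_1/\m^\Lambda V_1$. Choose a basis adapted to both, with weights $a_i,b_i\in[0,\Lambda]$. Then $Z(\sF)=\sum(e^{-sa_i}-e^{-s\Lambda})$, and similarly for $Z(\sF')=Z(\sF)$. The midpoint has weight at least $(a_i+b_i)/2$ on the $i$-th vector. Hence
\[
\tfrac12\sum_i\bigl(e^{-sa_i/2}-e^{-sb_i/2}\bigr)^2\le Z(\sF)-Z(\sF'')\le\epsilon.
\]
If $\epsilon$ is small in terms of $s$ and $\Lambda$, this forces $|a_i-b_i|\le1$ for all $i$.
\end{proof}

Fix such an $\sF$.

\begin{claim}\label{cl.valuation}
There is a valuation $v$ centered at $x$ with $v(\m\cap R_0)\ge1$ and $A_{X,\Delta}(v)\le d$, such that $\sF_2(f)\le v(f)+2\eta\Lambda$ for all $f\in R_0$.
\end{claim}

\begin{proof}[Proof of claim]
On $R_0[T]$, put $\sG(\sum f_jT^j)=\min_j\sF_j(f_j)$. This is a filtration by (A1) and (A3). Extend $\theta_e$ to $R_0[T]$ by sending $fT^j$ to $\theta_e(f)T^{j/p^e}$ if $p^e$ divides $j$, and to $0$ otherwise. For $q=p^{en}$, the map $f\mapsto\theta_e^n(f)^q$ extends to an element of $\End_{R^q}(R)$. So (A2) gives \eqref{eq.weak} for $\sG$ and all $\theta_e$, with $a=d$.

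Take $c\in R_0$ as in Lemma \ref{lem.kernel} for $\theta_1$, and an integer $j\ge\max\{j_0,w(c)\}$. By (A3), $\sF_{nj}(c^n)\le\eta\Lambda nj$ for all $n$. Thus $\hat\sG(cT^j)\le\eta\Lambda j$. Lemma \ref{lem.shilov}(b) gives a $d$-compatible semivaluation $u\ge\sG$ with
\[
u(c)+ju(T)\le\eta\Lambda j.
\]
As $u\ge0$, we get $u(c)<\infty$ and $u(T)\le\eta\Lambda$. By Lemma \ref{lem.kernel} and \eqref{eq.sup}, $v=u|_{R_0}$ is a valuation with $A_{X,\Delta}(v)\le d$. Finally, $\sF_2(f)\le u(fT^2)\le v(f)+2\eta\Lambda$.
\end{proof}

\begin{claim}\label{cl.lower}
Put $\mu=\hvol(x,X,\Delta)/d^d$. There is $C$, independent of $\eta,\sigma,\Lambda$, such that
\[
H_\sF(\lambda)\ge\frac{N\mu}{d!}\,(\lambda-1-2\eta\Lambda)_+^d-C(1+\lambda)^{d-1}\qquad\text{for }0\le\lambda\le\Lambda.
\]
\end{claim}

\begin{proof}[Proof of claim]
Choose $g_1,\dots,g_N\in G(k)$ whose evaluations form a basis of $W^*$. The map $f\mapsto(g_if)_i$ trivializes the pullback to $P$ of the bundle attached to $W$. So every $R$-linear map $\ell\colon V_1\to R$ can be written as $\ell(f)=\sum_is_i\cdot g_if$ with $s_i\in\sS$. The $s_i$ are the coordinates of an equivariant map $P\to W^*$. Since $W$ is stable under inversion, they lie in $V_1$. By (A1) and Claim \ref{cl.invariant},
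\[
\sF_2(\ell(f))\ge\min\{\sF_1(f),\Lambda\}-1.
\]

Fix an injection $V_1\to R^N$ with torsion cokernel. It maps $\{\sF_1\ge\lambda\}$ into $\mathfrak b^{\oplus N}$, where $\mathfrak b=\{f\in R\mid\sF_2(f)\ge\lambda-1\}$. The ideal $\mathfrak b$ contains $\m^{\lceil\lambda\rceil}$, so
\[
H_\sF(\lambda)\ge N\dim_kR/\mathfrak b-C(1+\lambda)^{d-1}.
\]
Claim \ref{cl.valuation} gives $\dim_kR/\mathfrak b\ge H_v(\lambda-1-2\eta\Lambda)$ and $\vol(v)\ge\mu$.

It remains to compare $H_v$ with $\vol(v)$, uniformly in $v$. Fix an injection $R_0^{p^d}\to F_*R_0$ with torsion cokernel. Since $\{v\ge\lambda\}^{[p]}\subset\{v\ge p\lambda\}$ and $v(\m\cap R_0)\ge1$, we get
\[
H_v(p\lambda)\le p^dH_v(\lambda)+C(1+\lambda)^{d-1}.
\]
Iterating yields $H_v(\lambda)\ge\vol(v)\lambda^d/d!-C(1+\lambda)^{d-1}$, with $C$ independent of $v$.
\end{proof}

Insert Claim \ref{cl.lower} into the inequality $s^dZ(\sF)\le s^d(1-e^{-s})^{-d}$. Let $\Lambda\to\infty$ with $\eta$ and $\sigma$ fixed, so that $s\to0$. We obtain
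\[
N\mu\int_0^\sigma e^{-\xi}\,\frac{(\xi-2\eta\sigma)_+^d}{d!}\,d\xi\le1.
\]
Letting $\eta\to0$ and then $\sigma\to\infty$ gives $N\mu\le1$. By Corollary \ref{cor.positive}, $\mu>0$. This proves Theorem \ref{thm.bound}.\qed

\begin{corollary}\label{cor.main}
The maps $\pistr(U)\to\piet(U)\to\piet(S^\circ)$ are isomorphisms of finite groups of order at most $d^d/\hvol(x,X,\Delta)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm.bound}, all monodromy groups are finite \'etale of bounded order. So every torsor $P\to U$ as above is a finite \'etale cover. Conversely, a connected Galois cover of $U$ defines a stratified bundle whose monodromy is its Galois group. This gives the first isomorphism and the bound.

The normalization of $S$ in a connected \'etale cover of $S^\circ$ is local, normal and excellent. Its completion is therefore a domain, and the second map is surjective. For injectivity, we may pass to the universal cover of $S^\circ$ and assume that $\piet(S^\circ)=1$.

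Let $R'$ be the finite $R$-algebra of functions on a connected \'etale cover of $U$. It descends to a finite algebra over a finitely generated $\sO^{\mathrm{sh}}_{X,x}$-subalgebra of $R$, \'etale above $S^\circ$. By Artin approximation, for every $n$ there is a finite $\sO^{\mathrm{sh}}_{X,x}$-algebra that agrees with $R'$ modulo $\m^n$ and is \'etale of the same degree over $S^\circ$. This cover of $S^\circ$ has a section, which extends to $S$ by normality.

Hence there are $R$-algebra maps $R'\to R/\m^n$ for all $n$. A finite polynomial system over a complete noetherian local ring that is solvable modulo every $\m^n$ is solvable \cite{PP}. So there is an $R$-algebra map $R'\to R$, and the cover is trivial.
\end{proof}

\begin{corollary}\label{cor.fano}
Let $(X,\Delta)$ be a projective KLT pair over $k$ with $-(K_X+\Delta)$ ample. Then $\pistr(X_{\mathrm{reg}})=\piet(X_{\mathrm{reg}})$ is finite.
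\end{corollary}

\begin{proof}
Choose $r$ such that $L=-r(K_X+\Delta)$ is Cartier. The affine cone over $(X,\Delta)$ with respect to $L$ is KLT \cite[Lemma 3.1]{Kollar}. Let $U$ be the preimage of $X_{\mathrm{reg}}$ in its completion at the vertex.

The sections of the pullback to $U$ of a stratified bundle $E$ form $\prod_jH^0(X_{\mathrm{reg}},E\otimes L^j)$. A horizontal section is killed by all the divided Euler operators, which act in degree $j$ by the numbers $\binom ji$ with $i\ge1$. So it has degree $0$ and comes from a horizontal section of $E$.

Let $G$ be the monodromy group of $E$, and let $H\subset G$ be that of its pullback. Applying the previous paragraph to all representations of $G$ gives $k[G]^H=k$. By Theorem \ref{thm.bound}, $H$ is finite \'etale of bounded order. Hence $G/H$ is affine, and so $G=H$.
\end{proof}

\subsection{Questions of interest}
The arguments above bound the order of the group but say little about its $p$-part. They also use the smoothness of $G$ in an essential way.

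\begin{question}\label{q.tame}
Is there a number $p_0(d)$ such that the order of $\pistr(U)$ is prime to $p$ whenever $p>p_0(d)$?
\end{question}

\begin{question}
Is there a single finite cover $S'\to S$ such that every torsor over $S^\circ$ under a finite $k$-group scheme extends to $S'$ after pullback?
\end{question}

\end{document}
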